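\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}

\title{Score function-based tests for polynomial threshold functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study tests of whether a binary response is the sign of a polynomial of degree $d$ in $p$ covariates, where the covariates are uniform on $\{-1,1\}^p$ or standard Gaussian. Testing by fitting the model uses $O(p^d)$ observations. We show that, for every fixed degree and separation, $\Theta(p^{d/2})$ random examples are necessary and sufficient. If the design points may be chosen, a number of nonadaptive queries independent of $p$ suffices. To our knowledge, results of either kind were previously available only for halfspaces. The tests never estimate the polynomial. They estimate a functional of the logistic score at zero by $U$-statistics of orthogonalized features, whose degeneracy gives the optimal sample size.
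\end{abstract}

\section{Introduction}

Before a classifier is trained, it is useful to know whether the model class can describe the labels at all. A \emph{polynomial threshold function} (PTF) of degree $d$ is the sign of a real polynomial of degree at most $d$. Given labels at points of $\{-1,1\}^p$ or $\R^p$, we wish to decide whether they follow a PTF, or whether every PTF errs with probability at least $\varepsilon$. One can fit the model and check the fit \cite{GGR}, which takes $O(p^d)$ observations for fixed $\varepsilon$. The problem is to determine how many are really needed.

For halfspaces, the case $d=1$, much is known. Matulef, O'Donnell, Rubinfeld and Servedio \cite{MORS} gave tests with $\mathrm{poly}(1/\varepsilon)$ queries under the uniform and the Gaussian distribution. Balcan, Blais, Blum and Yang \cite{BBBY} showed that $\sqrt p$ random Gaussian examples are necessary and sufficient up to logarithmic factors. Harms \cite{Harms} extended the upper bound to rotation-invariant distributions. Some assumption on the covariates is needed, since distribution-free testing from examples is nearly as costly as learning \cite{BFH}.

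These results leave open the case $d\ge2$, and we know of no earlier solution even for Gaussian quadratics. The tests of De, Mossel and Neeman \cite{DMN1,DMN2} concern functions of a bounded number of linear forms, which excludes quadratics of large rank. De, Li, Nadimpalli and Servedio \cite{DLNS} detect, from $O(p^{d/2})$ observations, whether a product distribution has been truncated by a PTF. In their problem the PTF structure is assumed and not tested. Diakonikolas and Kane \cite{DK} proved that the low-degree Fourier coefficients of a PTF determine it robustly. Estimating these coefficients, however, again takes order $p^d$ examples.

Our starting point is the score function-based test of Yang, Guo and Zhu \cite{YGZ} for high-dimensional linear models, which builds on \cite{ZC,GC}. It avoids estimating the coefficient under test by estimating the squared norm of the score with a $U$-statistic. It also orthogonalizes the covariates, so that the error terms become degenerate $U$-statistics of smaller order. We carry both steps over to PTFs and obtain three results, for every fixed $d$ and $\varepsilon$ and for both distributions.
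\begin{enumerate}
\item $O(p^{d/2})$ random examples suffice (Theorem \ref{thm:samples}).
\item $\Omega(p^{d/2})$ random examples are necessary (Theorem \ref{thm:lower}).
\item A number of nonadaptive queries depending only on $d$ and $\varepsilon$ suffices (Theorem \ref{thm:queries}).
\end{enumerate}
Both tests allow random labels and tolerate a small error rate under the null. We do not optimize the dependence on $d$ and $\varepsilon$, which is very large. For $d=1$ the earlier tests are better in that respect.

The main technical obstacle is that for $d\ge2$ the norm of the score is not enough. We use instead the average conditional variance of the population ridge logistic fit, which depends on the labels only through the score at zero. We then approximate this functional by a polynomial in the score, uniformly in $p$. The approximation applies the logistic link to a smoothed multiplication operator, and this avoids the heavy tails of polynomials of degree three or more. Iterative reconstruction of a bounded function from its low-degree coefficients goes back to \cite{TTV,DDFS}. Combining polynomial approximation with $U$-statistics to measure the quality of a fit without computing it is the approach of Kong and Valiant \cite{KV}. Extracting low-degree information from correlated queries follows \cite{MORS}.

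Section \ref{sec:score} introduces the score and shows why its norm fails. Section \ref{sec:criterion} gives the new criterion. Section \ref{sec:oracle} approximates it when the score is known. Section \ref{sec:tests} constructs the tests and gives the lower bound, and Section \ref{sec:concl} concludes. The Appendix contains all proofs.

We use the following notation. The space $(\Omega,\mu)$ is either $\{-1,1\}^p$ with the uniform law or $\R^p$ with the standard Gaussian law. We write $\|\cdot\|_r$ for the $L^r(\mu)$ norm and $\|\cdot\|=\|\cdot\|_2$. The space of real polynomials of degree at most $d$ is $\cP_d$, and $\Pi$ is the orthogonal projection onto it. We set $\sgn(0)=1$. Constants denoted by $C$ may change from line to line and never depend on $p$.

\section{The score function and its quadratic norm}
\label{sec:score}

Let $f:\Omega\to[-1,1]$ be measurable. A label at $x$ is a variable $Y\in\{-1,1\}$ with mean $f(x)$, drawn independently for each observation. If $f$ is Boolean, then $Y=f(x)$. With $X\sim\mu$ and $Y$ a label at $X$, put
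\[
\opt(f)=\inf_{u\in\cP_d}\Pr\{Y\ne\sgn u(X)\}.
\]
For $\varepsilon\in(0,1/2)$ we test
\begin{equation}\label{eq:problem}
\mathbb H_0:\ \opt(f)\le\varepsilon_0\qquad\text{versus}\qquad \mathbb H_1:\ \opt(f)\ge\varepsilon ,
\end{equation}
where $\varepsilon_0=\varepsilon_0(d,\varepsilon)>0$ is given by Theorem \ref{thm:criterion}. This contains the usual property testing problem, in which $f$ is Boolean and the null is $\opt(f)=0$. A test from \emph{random examples} sees independent copies $(X_i,Y_i)_{i\le n}$ of $(X,Y)$. A \emph{nonadaptive query} test chooses all its points in advance and then sees their labels.

\subsection{The orthogonalized score}

The logistic loss of $u\in\cP_d$ is
\[
\mathcal L(u)=\E\log\{1+e^{-2Yu(X)}\}=\E\log\{2\cosh u(X)\}-\E\{Yu(X)\}.
\]
Its gradient on $\cP_d$ is $\Pi\tanh u-S$, where
\[
S=\Pi f,\qquad \|S\|\le1 .
\]
Thus $S$ is the score at zero, up to sign. Its coefficients are also called the Chow parameters of $f$.

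We orthogonalize each monomial against those of lower degree. This gives the orthonormal basis $\phi_\alpha(x)=\prod_{j=1}^p H_{\alpha_j}(x_j)$, of degree $|\alpha|=\sum_j\alpha_j$. In the Gaussian case the $H_a$ are the normalized Hermite polynomials. On the cube $\alpha_j\in\{0,1\}$, $H_0=1$ and $H_1(x)=x$. With $K(x,x')=\sum_{|\alpha|\le d}\phi_\alpha(x)\phi_\alpha(x')$, we have $S=\E\{YK(X,\cdot)\}$. The statistic of the type used in \cite{YGZ} is therefore
\begin{equation}\label{eq:Tn}
T_n=\frac1{n(n-1)}\sum_{i\ne j}Y_iY_jK(X_i,X_j),\qquad \E T_n=\|S\|^2 .
\end{equation}

\subsection{The failure of $T_n$}

A Gaussian halfspace can be recognized from the norms of the degree-zero and degree-one parts of $S$. This is the basis of the Gaussian tests in \cite{MORS,BBBY}. The corresponding statement is false in degree two.

\begin{example}
Let $\mu$ be Gaussian and $d=2$. The PTF $\sgn(x_1x_2)$ has score $(2/\pi)x_1x_2$. Let $w=r^{-1/2}\sum_{j\le r}x_{2j-1}x_{2j}$ and $h=\sgn w$. By symmetry, $\Pi h$ has no part of degree zero or one. Moreover $\|\Pi h\|\ge\E|w|\to\sqrt{2/\pi}$ as $r\to\infty$. For large $r$ we can thus choose $\theta\le0.8$ so that $\|\Pi(\theta h)\|=2/\pi$. The scores of $\theta h$ and $\sgn(x_1x_2)$ then have the same norm in each degree, although $\opt(\theta h)=(1-\theta)/2\ge0.1$.
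\end{example}

A valid test must therefore use more of the score than these norms.

\section{A score function-based criterion}
\label{sec:criterion}

For $\lambda>0$ and $S\in\cP_d$, the ridge-penalized score equation is
\begin{equation}\label{eq:ridge}
\Pi\tanh u+\lambda u=S,\qquad u\in\cP_d .
\end{equation}
Its solutions are the fixed points of
\begin{equation}\label{eq:F}
F_S(u)=\frac{u-\Pi\tanh u+S}{1+\lambda}.
\end{equation}
On $\cP_d$ we have $u-\Pi\tanh u=\Pi(u-\tanh u)$, and $t\mapsto t-\tanh t$ is $1$-Lipschitz. Hence $F_S$ is a contraction with factor $(1+\lambda)^{-1}$. So \eqref{eq:ridge} has a unique solution $u_S$, and $\|u_S\|\le\|S\|/\lambda$. Our criterion is the average conditional variance of the fitted logistic model,
\[
\Psi_\lambda(S)=1-\|\tanh u_S\|^2 .
\]

\begin{theorem}\label{thm:criterion}
For every $d\ge1$ and $\varepsilon\in(0,1/2)$ there are $\lambda,\varepsilon_0\in(0,1)$, depending only on $d$ and $\varepsilon$, such that for all $p$ and $f$,
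\[
\opt(f)\le\varepsilon_0\ \Longrightarrow\ \Psi_\lambda(\Pi f)\le\frac{\varepsilon^2}{10},
\qquad
\opt(f)\ge\varepsilon\ \Longrightarrow\ \Psi_\lambda(\Pi f)\ge\frac{\varepsilon^2}{5}.
\]
\end{theorem}

The logistic model is not assumed to hold under either hypothesis. In the Gaussian case both $\lambda$ and $\varepsilon_0$ can be taken of order $\varepsilon^{4d+4}$ for fixed $d$. On the cube, the first implication relies on the theorem of \cite{DK}, stated in Lemma \ref{lem:chow}.

\section{The oracle test}
\label{sec:oracle}

If $S$ were known, we could compare $\Psi_\lambda(S)$ with $3\varepsilon^2/20$. In this section we replace $\Psi_\lambda$ by a polynomial whose terms can be estimated without knowing $S$.

For $\rho\in[0,1]$, a \emph{$\rho$-correlated copy} $X'$ of $x$ is defined as follows. In the Gaussian case, $X'=\rho x+\sqrt{1-\rho^2}Z$ with $Z\sim\mu$. On the cube, each coordinate is independently kept with probability $\rho$ and otherwise resampled. The noise operator $N_\rho v(x)=\E v(X')$ is self-adjoint, contracts every $L^r(\mu)$, and satisfies $N_\rho\phi_\alpha=\rho^{|\alpha|}\phi_\alpha$.

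\begin{definition}
A \emph{marked tree} $t$ is a finite rooted tree with a number $\rho_e\in[0,1]$ on each edge and a list $a_1,\dots,a_k$ of vertices, with repetitions allowed. Draw the point at the root from $\mu$. Give each child an independent $\rho_e$-correlated copy of the point at its parent. Writing $X^{(a)}$ for the point at vertex $a$, define the $k$-linear form
\[
\Lambda_t(v_1,\dots,v_k)=\E\prod_{l=1}^k v_l(X^{(a_l)}).
\]
We call $\Lambda_t(S)=\Lambda_t(S,\dots,S)$ a \emph{tree moment} of $S$. For $k=0$ it equals $1$.
\end{definition}

The tree with one vertex, marked twice, gives $\|S\|^2$, the target of $T_n$. Finitely many tree moments supply the information that this one misses.

\begin{theorem}\label{thm:approx}
For every $d\ge1$, $\lambda>0$ and $\eta\in(0,1)$ there are a finite family $\cT$ of marked trees and real numbers $b_t$, depending only on $d$, $\lambda$ and $\eta$, such that
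\[
\Bigl|\Psi_\lambda(S)-\sum_{t\in\cT}b_t\Lambda_t(S)\Bigr|\le\eta
\]
for all $p$ and all $S\in\cP_d$ with $\|S\|\le1$.
\end{theorem}

A natural attempt is to replace $\tanh u(x)$ in \eqref{eq:F} by a polynomial in $u(x)$. This comes with no general guarantee, since for $d\ge3$ the law of $u(X)$ need not be determined by its moments \cite{Berg}. We apply a polynomial to the operator $v\mapsto N_\rho(uN_\rho v)$ instead. That operator is bounded by hypercontractivity, so uniform approximation on a compact interval is enough.

From now on $\lambda$ and $\varepsilon_0$ are as in Theorem \ref{thm:criterion}, and $\cT$ and $b_t$ are as in Theorem \ref{thm:approx} with $\eta=\varepsilon^2/40$. We write $\widetilde\Psi(S)=\sum_tb_t\Lambda_t(S)$.

\section{The tests with unknown score}
\label{sec:tests}

\subsection{Random examples}

Let $k_t$ be the number of marks of $t$, and let $k_*=\max(1,\max_tk_t)$. Take disjoint batches $I_1,\dots,I_{k_*}$ of $m=\lfloor n/k_*\rfloor$ observations each. Define
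\[
\widehat S_l=\frac1m\sum_{i\in I_l}Y_iK(X_i,\cdot),\qquad
M_n=\sum_{t\in\cT}b_t\Lambda_t(\widehat S_1,\dots,\widehat S_{k_t}).
\]
Like \eqref{eq:Tn}, each term averages products of labels of distinct observations. We reject $\mathbb H_0$ when $M_n>3\varepsilon^2/20$.

\begin{theorem}\label{thm:samples}
There is $C=C(d,\varepsilon)$ such that, for all $p$, all $f$ and all $n\ge Cp^{d/2}$,
\[
\E M_n=\widetilde\Psi(S),\qquad \Var(M_n)\le Cp^{d/2}/n .
\]
Both error probabilities of the test for \eqref{eq:problem} are at most $Cp^{d/2}/n$.
\end{theorem}

When $n\asymp p^{d/2}$, the squared error of each $\widehat S_l$ is of order $p^{d/2}$, so the score itself is not estimated at all. The theorem holds because of orthogonalization. A coefficient $\Lambda_t(\phi_{\alpha_1},\dots,\phi_{\alpha_k})$ vanishes unless every coordinate that occurs in it occurs in at least two arguments. As a result, the degenerate component of $M_n$ of order $a$ has variance $O\{(p^{d/2}/n)^a\}$. For fixed $d$ and $\varepsilon$, the statistic can be computed with polynomially many operations in $n$ and $p$, by expansion in the basis $\phi_\alpha$.

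\subsection{Optimality of the sample size}

\begin{theorem}\label{thm:lower}
Fix $d\ge1$ and $\varepsilon\in(0,1/2)$, and let $p$ be large enough. Consider any test based on $n\le\frac1{10}\binom pd^{1/2}$ random examples. Its largest type I error over PTFs and its largest type II error over Boolean functions with $\opt(f)\ge\varepsilon$ add up to at least $3/4$.
\end{theorem}

The proof uses a random PTF, as in \cite{BBBY,DLNS}. Together with Theorem \ref{thm:samples}, it shows that the sample complexity is $\Theta(p^{d/2})$ for every fixed $d$ and $\varepsilon$, with no logarithmic factor.

\subsection{Queries}

If the design points can be chosen, we can sample the trees directly, and the dimension plays no role.

\begin{theorem}\label{thm:queries}
There is $Q=Q(d,\varepsilon)$ such that, for every $p$, problem \eqref{eq:problem} has a test with at most $Q$ nonadaptive queries whose error probabilities are both at most $1/3$.
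\end{theorem}

In particular, PTFs of any fixed degree are testable with a constant number of queries, both on the cube and in Gaussian space. Repeating either test and taking a majority vote makes the error probabilities exponentially small in the number of repetitions.

\section{Conclusions}
\label{sec:concl}

For fixed degree and separation, testing a polynomial threshold model takes $\Theta(p^{d/2})$ random examples, or a number of queries that does not grow with $p$. Both upper bounds come from one functional of the score, expressed through tree moments.

The results have three limitations. The construction nests polynomials of large degree many times, so the constants are far too large for practical use, and we do not know whether they can be polynomial in $1/\varepsilon$. The tolerance $\varepsilon_0$ is much smaller than $\varepsilon$, so we do not estimate $\opt(f)$ to arbitrary accuracy. Finally, the covariate distribution is assumed to be known.

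\appendix
\section*{Appendix}

Section \ref{app:proofs} proves the theorems. Section \ref{app:lemmas} contains the lemmas they use. Throughout, an expectation such as $\E|u|$ is taken under $\mu$, and we write $u$ for $u(X)$.

\section{Proofs of the theorems in the main text}
\label{app:proofs}

\subsection{Proof of Theorem \ref{thm:criterion}}

For any $\lambda>0$, put $u=u_{\Pi f}$, $g=\tanh u$ and $\Psi=\Psi_\lambda(\Pi f)=\E\sech^2u$. Equation \eqref{eq:ridge} says that $\Pi(f-g)=\lambda u$. Taking the inner product with $u$ gives
\[
\E(Yu)=\E(fu)=\E(|u||g|)+\lambda\|u\|^2 .
\]
For real $z$ we have $|z|(1-|\tanh z|)\le|z|\sech^2z\le\sech z$. Therefore
\begin{equation}\label{eq:basic}
\E(|u|-Yu)+\lambda\|u\|^2=\E\{|u|(1-|g|)\}\le\E\sech u\le\Psi^{1/2}\le1 .
\end{equation}
Both terms on the left are nonnegative.

\emph{The alternative.} If $Y\ne\sgn u$, then $|u|-Yu=2|u|$. Also $1\{|u|<1\}\le\cosh(1)\sech u$. By \eqref{eq:basic},
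\[
\opt(f)\le\Pr(|u|<1)+\tfrac12\E(|u|-Yu)\le\bigl(\cosh(1)+\tfrac12\bigr)\Psi^{1/2}\le(5\Psi)^{1/2}.
\]
This proves the second implication, for every $\lambda$.

\emph{The null.} Let $\kappa=\varepsilon^2/20$, and let $\delta=\delta(d,\kappa)\le1$ be given by Lemma \ref{lem:chow}. Set $\lambda=\delta^2/4$ and $\varepsilon_0=\delta^2/32$. By \eqref{eq:basic},
\[
\|\Pi(f-g)\|=\lambda\|u\|\le\sqrt\lambda=\delta/2 .
\]
If $\opt(f)\le\varepsilon_0$, some PTF $h$ has $\Pr(Y\ne h)\le2\varepsilon_0$. Then $\E|f-h|=2\Pr(Y\ne h)\le4\varepsilon_0$, so $\|f-h\|^2\le8\varepsilon_0=\delta^2/4$. Hence $\|\Pi(h-g)\|\le\delta$, and Lemma \ref{lem:chow} gives $\E|h-g|\le\kappa$. Since $|h|=1$,
\[
\Psi=\E(1-g^2)\le2\E(1-|g|)\le2\E|h-g|\le\varepsilon^2/10 .\qquad\qed
\]

\subsection{Proof of Theorem \ref{thm:approx}}

\emph{An approximate iteration.} Choose $\xi\in(0,1]$ with $\xi(1+1/\lambda)\le\eta/6$, and an integer $L$ with $(1+\lambda)^{-L}/\lambda\le\eta/6$. Let $G$ be the map of Lemma \ref{lem:operator} for $R=3/\lambda$ and this $\xi$. Define
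\[
v_0=0,\qquad v_{i+1}=\frac{v_i-\Pi G(v_i)+S}{1+\lambda}\in\cP_d .
\]
We claim that
\begin{equation}\label{eq:iter}
\|v_i-u_S\|\le\frac{(1+\lambda)^{-i}+\xi}{\lambda}\qquad\text{for all }i\ge0 .
\end{equation}
This holds for $i=0$ because $\|u_S\|\le1/\lambda$. If it holds for $i$, then $\|v_i\|\le3/\lambda$, so $\|v_{i+1}-F_S(v_i)\|\le\xi/(1+\lambda)$. The contraction property gives
\[
\|v_{i+1}-u_S\|\le\frac{\|v_i-u_S\|+\xi}{1+\lambda},
\]
which yields \eqref{eq:iter} for $i+1$.

Since $\tanh$ is $1$-Lipschitz, $\|G(v_L)-\tanh u_S\|\le\xi+\|v_L-u_S\|\le\eta/3$. As $\|\tanh u_S\|\le1$, it follows that
\begin{equation}\label{eq:approx}
\bigl|\Psi_\lambda(S)-\{1-\E G(v_L)^2\}\bigr|\le\frac\eta3\Bigl(2+\frac\eta3\Bigr)\le\eta .
\end{equation}

\emph{Expansion in trees.} For a marked tree $t$, let
\[
R_t(S)(x)=\E\Bigl\{\prod_lS(X^{(a_l)})\Bigm|X^{(\mathrm{root})}=x\Bigr\}.
\]
Let $\mathcal E$ be the set of finite linear combinations of the maps $R_t$, with coefficients independent of $p$. It contains the constant $1$ and the identity $S\mapsto S$. It is closed under pointwise products, by identifying the roots of two trees. It is closed under every $N_\rho$, by attaching a new root.

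By induction on the tree, $R_t(S)$ is a polynomial of degree at most $k_td$. For any $D\ge d$, the Vandermonde system
\[
\sum_{i=0}^Dc_i(i/D)^j=1\{j\le d\},\qquad 0\le j\le D,
\]
with $0^0=1$, has a solution. It gives $\Pi=\sum_ic_iN_{i/D}$ on $\cP_D$ for every $p$. So $\mathcal E$ is also closed under $\Pi$.

The map $G$ is built from $1$ by products with its argument, noise operators and linear combinations. Hence $v_1,\dots,v_L$ and $1-G(v_L)^2$ belong to $\mathcal E$. Finally, $\E R_t(S)=\Lambda_t(S)$, so \eqref{eq:approx} is the assertion. \qed

\subsection{Proof of Theorem \ref{thm:samples}}

Identify an element of $\cP_d$ with its coefficient vector, and write $\widehat S_l=S+\zeta_l$. The $\zeta_l$ are independent and centered. For a unit vector $v\in\cP_d$,
\[
\E\langle\zeta_l,v\rangle^2=m^{-1}\Var\{Yv(X)\}\le m^{-1}.
\]
Thus each covariance matrix is at most $m^{-1}I$.

Fix a tree $t$ with $k$ marks. For $A\subseteq\{1,\dots,k\}$, let $\Lambda_{t,A}$ be the form obtained by fixing the arguments outside $A$ at $S$. By multilinearity,
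\[
\Lambda_t(\widehat S_1,\dots,\widehat S_k)-\Lambda_t(S)=\sum_{A\ne\emptyset}\Lambda_{t,A}\bigl((\zeta_l)_{l\in A}\bigr).
\]
The summands are centered and uncorrelated. The covariance matrix of $\bigotimes_{l\in A}\zeta_l$ is the tensor product of the individual covariance matrices, so it is at most $m^{-|A|}I$. Lemma \ref{lem:hs} then gives, for $m\ge p^{d/2}$,
\[
\Var\Lambda_t(\widehat S_1,\dots,\widehat S_k)\le\sum_{A\ne\emptyset}m^{-|A|}\|\Lambda_{t,A}\|_{\rm HS}^2
\le C\sum_{a=1}^k\Bigl(\frac{p^{d/2}}m\Bigr)^a\le C\frac{p^{d/2}}m .
\]
Summing over the finite family $\cT$ gives the mean and the variance bound for $M_n$.

By Theorems \ref{thm:criterion} and \ref{thm:approx}, $\widetilde\Psi(S)\le5\varepsilon^2/40$ under $\mathbb H_0$ and $\widetilde\Psi(S)\ge7\varepsilon^2/40$ under $\mathbb H_1$. The threshold is $6\varepsilon^2/40$. An error therefore requires $|M_n-\E M_n|\ge\varepsilon^2/40$, and Chebyshev's inequality completes the proof. \qed

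\subsection{Proof of Theorem \ref{thm:lower}}

Let $P_*$ be the law of $n$ examples whose labels are independent fair signs, independent of the points. We show that a mixture of nulls and a mixture of alternatives are both close to $P_*$.

\emph{The null mixture.} Put $B=\binom pd$. Let $z(x)\in\R^B$ list the products of $d$ distinct coordinates of $x$, and let $e(x)$ be $z(x)$ divided by its Euclidean norm. Draw $W\sim N(0,I_B)$ and take the PTF $f(x)=\sgn\{W^\top z(x)\}$. Given the points, the labels are the signs of an $N(0,\Gamma)$ vector, where $\Gamma_{ij}=e(X_i)^\top e(X_j)$.

Invariance of $\mu$ under sign changes and permutations gives $\E\{e(X)e(X)^\top\}=I_B/B$. Thus $\E\Gamma_{ij}^2=1/B$ for $i\ne j$, and $\E\|\Gamma-I\|_F\le n/\sqrt B$, where $\|\cdot\|_F$ is the Frobenius norm.

Suppose $\|\Gamma-I\|_F\le1/2$, and let $\gamma_i$ be the eigenvalues of $\Gamma-I$. The Kullback--Leibler divergence of $N(0,\Gamma)$ from $N(0,I)$ is then
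\[
\tfrac12\sum_i\{\gamma_i-\log(1+\gamma_i)\}\le\tfrac12\|\Gamma-I\|_F^2 .
\]
By Pinsker's inequality in this case, and trivially otherwise, the total variation distance is at most $2\|\Gamma-I\|_F$. The null mixture is therefore within $2n/\sqrt B\le1/5$ of $P_*$.

\emph{The alternative mixture.} Draw $F:\{-1,1\}^p\to\{-1,1\}$ uniformly at random, and put $f(x)=F(\sgn x_1,\dots,\sgn x_p)$. When the points lie in distinct orthants, their labels are independent fair signs. This mixture is thus within $n^22^{-p}=o(1)$ of $P_*$.

It remains to show that $f$ is far from all PTFs. Let $Z=(|X_1|,\dots,|X_p|)$, which is independent of the signs of the coordinates, and let $\circ$ denote the coordinatewise product. With $h$ ranging over PTFs,
\[
0\le1-2\opt(f)=\sup_h\E(fh)\le\E_Z\sup_h2^{-p}\sum_{c\in\{-1,1\}^p}F(c)h(c\circ Z).
\]
The class of PTFs has VC dimension at most $V=\dim\cP_d\le(p+1)^d$. By Sauer's lemma, it has at most $(2^p+1)^V$ patterns on the points $c\circ Z$. The expected maximum of $J$ averages of $2^p$ fair signs is at most $(2\cdot2^{-p}\log J)^{1/2}$. Hence
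\[
\E_F\{1-2\opt(f)\}\le\{2V2^{-p}\log(2^p+1)\}^{1/2}\to0 .
\]
By Markov's inequality, $\opt(f)\ge\varepsilon$ with probability $1-o(1)$. Conditioning on this event moves the mixture by $o(1)$. The two error probabilities of any test therefore add up to at least $1-1/5-o(1)$. \qed

\subsection{Proof of Theorem \ref{thm:queries}}

We first approximate $S$ by noise operators applied to $f$. For $s\in(0,1/d)$, choose $c_0,\dots,c_d$ with $\sum_{i=0}^dc_i(is)^j=1$ for $0\le j\le d$. This is the fixed Vandermonde system $\sum_ic_ii^j=s^{-j}$, so $|c_i|\le C_ds^{-d}$. Put
\[
S'=\sum_{i=0}^dc_iN_{is}f .
\]
Let $f_j$ be the part of $f$ of degree $j$, and let $r=\max(k_*,2)$. Lemma \ref{lem:hyper} gives $\|f_j\|_r\le r^{j/2}$ and $\|S\|_r\le r^{d/2}$. The parts of $S'$ and $S$ of degree at most $d$ agree. If $ds\sqrt r\le1/2$, then
\[
\|S'-S\|_r\le\sum_{j>d}\Bigl|\sum_ic_i(is)^j\Bigr|r^{j/2}\le Cs^{-d}\sum_{j>d}(ds\sqrt r)^j\le Cs .
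\]
Every point of a tree has law $\mu$. Replacing one argument at a time and applying H\"older's inequality gives $|\Lambda_t(S')-\Lambda_t(S)|\le Cs$ for each $t\in\cT$. We can therefore fix $s=s(d,\varepsilon)$ so that $|\widetilde\Psi(S')-\widetilde\Psi(S)|\le\varepsilon^2/80$.

Next, for a tree with $k$ marks,
\[
\Lambda_t(S')=\sum_{i_1,\dots,i_k}c_{i_1}\cdots c_{i_k}\,\Lambda_t(N_{i_1s}f,\dots,N_{i_ks}f).
\]
Each form on the right is the mean of the following $\pm1$ variable. Sample the points of the tree. For each $l$, query a label at an independent $(i_ls)$-correlated copy of $X^{(a_l)}$. Multiply the $k$ labels.

Thus $\widetilde\Psi(S')$ is a linear combination of means of $\pm1$ variables, each obtained from at most $k_*$ nonadaptive queries. The number of terms and their coefficients depend only on $d$ and $\varepsilon$. By Chebyshev's inequality, a number of repetitions depending only on $d$ and $\varepsilon$ estimates $\widetilde\Psi(S')$ with error less than $\varepsilon^2/80$, with probability at least $2/3$. On that event the estimate is within less than $\varepsilon^2/40$ of $\widetilde\Psi(S)$. Comparing it with $3\varepsilon^2/20$ gives the correct decision, as in the proof of Theorem \ref{thm:samples}. \qed

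\section{Some useful lemmas}
\label{app:lemmas}

\begin{lemma}[Hypercontractivity; see {\cite[Chapters 9 and 11]{OD}}]\label{lem:hyper}
Let $r\ge2$. If $\rho^2\le1/(r-1)$, then $\|N_\rho v\|_r\le\|v\|_2$ for all $v\in L^2(\mu)$. If $v\in\cP_j$, then $\|v\|_r\le(r-1)^{j/2}\|v\|_2$.
\end{lemma}

\begin{lemma}\label{lem:chow}
For every $d\ge1$ and $\kappa\in(0,1)$ there is $\delta=\delta(d,\kappa)\in(0,1]$, independent of $p$, with the following property. If $h$ is a PTF of degree $d$ and $g:\Omega\to[-1,1]$ satisfies $\|\Pi(h-g)\|\le\delta$, then $\E|h-g|\le\kappa$.
\end{lemma}

\begin{proof}
On the cube this is the main theorem of Diakonikolas and Kane \cite{DK}. The Gaussian case is standard. Write $h=\sgn u$ with $u\in\cP_d$ and $\|u\|=1$. The Carbery--Wright inequality \cite{CW} states that $\Pr(|u|\le z)\le C_0dz^{1/d}$ for all $z>0$, with an absolute constant $C_0\ge1$. Since $(h-g)u=|h-g||u|$,
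\[
\E|h-g|\le2\Pr(|u|\le z)+z^{-1}\langle\Pi(h-g),u\rangle\le2C_0dz^{1/d}+\delta/z .
\]
Take $z=\{\kappa/(4C_0d)\}^d$ and $\delta=\kappa z/2$.
\end{proof}

\begin{lemma}\label{lem:operator}
For every $d\ge1$, $R>0$ and $\xi>0$ there are $\rho\in(0,1)$ and a real polynomial $q$, depending only on $d$, $R$ and $\xi$, with the following property. Put
\[
A_uv=N_\rho(uN_\rho v),\qquad G(u)=q(A_u)1 .
\]
Then $\|G(u)-\tanh u\|\le\xi$ for all $p$ and all $u\in\cP_d$ with $\|u\|\le R$.
\end{lemma}

\begin{proof}
We work in complex $L^2(\mu)$. The first bound of Lemma \ref{lem:hyper} remains valid there, since $|N_\rho v|\le N_\rho|v|$. Let $r=1+\rho^{-2}>2$ and $1/r+1/r'=1/2$. By H\"older's inequality and Lemma \ref{lem:hyper},
\[
\|A_uv\|\le\|u\|_{r'}\|N_\rho v\|_r\le B\|v\|,\qquad B=(r'-1)^{d/2}R .
\]
So $A_u$ is a bounded self-adjoint operator with spectrum in $[-B,B]$.

Let $e_z=\exp(\mathrm izu)$ for real $z$. Let $X\sim\mu$, let $X'$ be a $\rho$-correlated copy of $X$, and let $X''$ be a $\rho$-correlated copy of $X'$. Expanding $u$ in the basis $\phi_\alpha$ gives
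\[
\E\{u(X')-u(X)\}^2\le2d(1-\rho)R^2,\qquad \E\{u(X'')-u(X)\}^2\le4d(1-\rho)R^2 .
\]
We also have $|e_z(X'')-e_z(X)|^4\le4z^2\{u(X'')-u(X)\}^2$ and
\[
A_ue_z(X)=\E\{u(X')e_z(X'')\mid X\}.
\]
By Jensen's and H\"older's inequalities,
\begin{align*}
\|A_ue_z-ue_z\|&\le\|u(X')-u(X)\|_2+\|u\|_4\,\|e_z(X'')-e_z(X)\|_4\\
&\le C(1+|z|)(1-\rho)^{1/4},
\end{align*}
where $C$ depends only on $d$ and $R$.

The map $z\mapsto e_z$ is continuously differentiable in $L^2(\mu)$, with derivative $\mathrm iue_z$. Hence
\[
\frac{d}{dy}\bigl\{e^{\mathrm i(z-y)A_u}e_y\bigr\}=\mathrm i\,e^{\mathrm i(z-y)A_u}(ue_y-A_ue_y).
\]
The operator $e^{\mathrm i(z-y)A_u}$ is unitary and $e_0=1$. Integrating from $0$ to $z$ gives
\[
\|e_z-e^{\mathrm izA_u}1\|\le C|z|(1+|z|)(1-\rho)^{1/4}.
\]
Now use the identity $\tanh x=\int_0^\infty\sin(zx)/\sinh(\pi z/2)\,dz$, both pointwise for $u$ and spectrally for $A_u$. It yields
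\[
\|\tanh u-\tanh(A_u)1\|\le C(1-\rho)^{1/4}\int_0^\infty\frac{z(1+z)}{\sinh(\pi z/2)}\,dz ,
\]
and the integral is finite. Choose $\rho$ so that the right side is at most $\xi/2$. This fixes $B$. By the Weierstrass theorem, choose $q$ with $|q-\tanh|\le\xi/2$ on $[-B,B]$. The spectral theorem gives $\|q(A_u)1-\tanh(A_u)1\|\le\xi/2$.
\end{proof}

The next lemma is a form of the generalized H\"older inequality of Finner \cite{Finner}.

\begin{lemma}\label{lem:cs}
Let $E$ be a finite set with subsets $E_1,\dots,E_k$, such that every element of $E$ lies in at least two of them. Let $w_l$ be a nonnegative array indexed by $j_{E_l}=(j_e)_{e\in E_l}$, with $j_e\in\{1,\dots,p\}$. Then
\[
\sum_{j_E}\prod_{l=1}^kw_l(j_{E_l})\le\prod_{l=1}^k\|w_l\|_{\ell_2}.
\]
\end{lemma}

\begin{proof}
We use induction on $|E|$, the case $E=\emptyset$ being trivial. Pick $e\in E$, lying in $r\ge2$ of the subsets, and sum over $j_e$ first. By H\"older's inequality and $\|\cdot\|_{\ell_r}\le\|\cdot\|_{\ell_2}$, the sum can only increase if we replace each of these $r$ arrays by its $\ell_2$ norm in $j_e$. The new arrays have the same total $\ell_2$ norms, and they satisfy the hypothesis for $E\setminus\{e\}$.
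\end{proof}

\begin{lemma}\label{lem:hs}
Let $t$ be a tree with $k$ marks, and let $S\in\cP_d$ with $\|S\|\le1$. For $A\subseteq\{1,\dots,k\}$, let $\Lambda_{t,A}$ be the form on $\cP_d^{|A|}$ obtained from $\Lambda_t$ by fixing the arguments outside $A$ at $S$. Let $\|\Lambda_{t,A}\|_{\rm HS}^2$ be the sum of its squared coefficients in the basis $\phi_\alpha$. Then
\[
\|\Lambda_{t,A}\|_{\rm HS}^2\le C(k,d)\,p^{d|A|/2}.
\]
\end{lemma}

\begin{proof}
View $(\alpha_1,\dots,\alpha_k)$ as a $k\times p$ matrix with rows $\alpha_l$. By H\"older's inequality and Lemma \ref{lem:hyper},
\[
|\Lambda_t(\phi_{\alpha_1},\dots,\phi_{\alpha_k})|\le k^{kd/2}.
\]
The $p$ coordinates of the tree process are independent, so this coefficient equals
\[
\prod_{j=1}^p\E\prod_{l=1}^kH_{\alpha_{lj}}\bigl(X^{(a_l)}_j\bigr).
\]
Since $H_a$ has mean zero for $a\ge1$, the coefficient vanishes if some column of the matrix has exactly one nonzero entry.

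The \emph{shape} of the matrix is what remains after its zero columns are deleted. A shape has at most $kd$ columns, so the number of shapes is bounded in terms of $k$ and $d$. The matrix is determined by its shape and the increasing positions $(j_e)$ of its nonzero columns $e$. With $S_\alpha=\langle S,\phi_\alpha\rangle$, the coefficient of $\Lambda_{t,A}$ at $(\alpha_l)_{l\in A}$ is
\[
\sum_{(\alpha_l)_{l\notin A}}\Lambda_t(\phi_{\alpha_1},\dots,\phi_{\alpha_k})\prod_{l\notin A}S_{\alpha_l}.
\]
Split this sum according to the shape. By the triangle inequality, it suffices to bound the Hilbert--Schmidt norm of the contribution of one shape, in which every column has at least two nonzero entries.

Divide the columns of that shape into three sets. Those in $U$ have nonzero entries only in rows of $A$. Those in $O$ have nonzero entries only in rows outside $A$. The others form $J$. The rows in $A$ have at most $d|A|$ nonzero entries in total, and each column of $U$ uses at least two. Hence
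\begin{equation}\label{eq:count}
|U|\le d|A|/2 .
\end{equation}

For $l\notin A$, let $E_l\subseteq J\cup O$ be the set of columns with a nonzero entry in row $l$. If the positions $j_{E_l}$ are increasing, they determine a multi-index $\alpha_l$, and we put $w_l(j_{E_l})=|S_{\alpha_l}|$. Otherwise we put $w_l(j_{E_l})=0$. Distinct increasing positions give distinct multi-indices, so $\|w_l\|_{\ell_2}\le1$.

For the given shape, the rows $(\alpha_l)_{l\in A}$ determine the positions $j_{U\cup J}$ and are determined by them. Dropping the remaining order constraints, the squared norm of the contribution is at most
\[
k^{kd}\sum_{j_U}\sum_{j_J}\Bigl\{\sum_{j_O}\prod_{l\notin A}w_l(j_{E_l})\Bigr\}^2 .
\]
Each column in $O$ lies in at least two of the sets $E_l$. For fixed $j_J$, Lemma \ref{lem:cs} bounds the square of the expression in braces by $\prod_{l\notin A}W_l(j_{E_l\cap J})$, where
\[
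W_l(j_{E_l\cap J})=\sum_{j_{E_l\cap O}}w_l(j_{E_l})^2 .
\]
Each column in $J$ lies in at least one $E_l$. Therefore
\[
\sum_{j_J}\prod_{l\notin A}W_l(j_{E_l\cap J})\le\prod_{l\notin A}\ \sum_{j_{E_l\cap J}}W_l(j_{E_l\cap J})=\prod_{l\notin A}\|w_l\|_{\ell_2}^2\le1 .
\]
The sum over $j_U$ contributes a factor $p^{|U|}$, and \eqref{eq:count} completes the proof.
\end{proof}

\end{document}
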